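\documentclass[12pt,a4paper]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[left=2.8cm, right=2.8cm, top=3.0cm, bottom=3.0cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\La}{\mathcal{L}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\title{Exponential separation of closed geodesics in dimensions $\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For almost every Riemannian or Finsler metric of class $C^r$, $3\le r<\infty$, on a compact manifold of dimension at least three, the prime closed geodesics of length $\le T$ are simple and keep a distance $\ge e^{-CT}$ from each other and from themselves. By a theorem of Contreras the exponential rate is optimal. For $C^\infty$ metrics the bound holds up to an arbitrarily slowly growing factor in the exponent. In every dimension $\ge2$ we also show that the number of closed geodesics of almost every $C^r$ metric grows at most exponentially.
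\end{abstract}
\maketitle

\section{Results}
Let $M$ be a compact connected smooth manifold without boundary, of dimension $n\ge2$. We fix an auxiliary smooth Riemannian metric with distance $d$, and regard its unit sphere bundle $\pi:X\to M$ as the space of \emph{directions}. A \emph{Finsler metric} of class $C^r$ is a positively homogeneous function $f$ on $TM$ which, off the zero section, is positive and $C^r$ and for which $f^2$ has positive definite Hessian along the fibres. Riemannian metrics are \emph{reversible} Finsler metrics, i.e.\ they satisfy $f(-v)=f(v)$.

Geodesics are parametrized by arc length. A closed geodesic $c:\R/L\Z\to M$ is \emph{prime} if $L$ is its least period. Two prime closed geodesics are \emph{geometrically distinct} if they do not differ just by a shift of the parameter and, for a reversible metric, possibly a change of orientation. Let $N(T)$ be the number of geometrically distinct prime closed geodesics of length $\le T$. Their \emph{separation} $\Delta(T)$ is the infimum of all numbers
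$$
d\big(c(t),\tilde c(\tilde t\,)\big)\qquad\text{and}\qquad \frac{d\big(c(t),c(t')\big)}{|t-t'|}\quad(t\ne t').
$$
Here $c,\tilde c$ run through the prime closed geodesics of length $\le T$, they are geometrically distinct in the first expression, and $|t-t'|$ is the distance in $\R/L\Z$. If $\Delta(T)>0$, these geodesics are simple and pairwise disjoint.

Rademacher~\cite{Ra} proved that $\Delta(T)>0$ for all $T$ if $n\ge3$ and the metric is a Baire generic Riemannian or reversible Finsler metric. Our main result determines the order of $\log\Delta(T)$ that can be guaranteed.

\begin{theorem}\label{thm:one}
Let $n\ge3$ and let $r\ge3$ be an integer. There is a compactly supported probability measure $\mu$ on $C^r(M)$ with the following property. For every Riemannian or reversible Finsler metric $f$ of class $C^r$, every $\epsilon>0$ and $\mu$-almost every $u$, there is a constant $C$ such that the metric $e^{\epsilon u}f$ satisfies
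$$
\Delta(T)\ge e^{-CT}\qquad\text{for all }T>0 .
$$
The same holds for all Finsler metrics $f$ of class $C^r$, reversible or not, with a measure $\mu$ on $C^r(X)$ and for $0<\epsilon\le\epsilon_0(f)$.
\end{theorem}

The measure does not depend on $f$, so the estimate is \emph{prevalent} in the sense of~\cite{HSY}. Letting $\epsilon\to0$, we see that it holds for a dense set of metrics, and for a dense set in each reversible conformal class. For smooth metrics we lose an arbitrarily slowly growing factor.

\begin{theorem}\label{thm:two}
Let $h(T)\to\infty$ as $T\to\infty$. Then Theorem~\ref{thm:one} holds for $r=\infty$, with measures depending on $h$, and with the conclusion $\Delta(T)\ge e^{-Th(T)}$ for all large $T$.
\end{theorem}

The proof also gives a quantitative bumpy metrics theorem, which includes surfaces.

\begin{theorem}\label{thm:three}
Let $n\ge2$. With $f,\epsilon,\mu$ as in Theorem~\ref{thm:one}, for $\mu$-almost every $u$ there is a constant $C$ such that $e^{\epsilon u}f$ has the following properties for all $T>0$.

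(a) $N(T)\le e^{CT}$.

(b) The eigenvalues of the linearized Poincar\'e map of any prime closed geodesic of length $\le T$ have distance $\ge e^{-CT}$ from all roots of unity of order $\le T$.

In the setting of Theorem~\ref{thm:two} both statements hold for large $T$ with $h(T)$ in place of $C$.
\end{theorem}

It is an open condition that the closed geodesics up to a given length be non-degenerate and the prime ones simple and disjoint, cf.~\cite[Sec.~5]{Ra}. Hence these theorems contain the genericity statement of~\cite{Ra}. Other qualitative results are due to White~\cite{Wh} for generic metrics in a Riemannian conformal class, to Dahinden and de Pooter~\cite{DP} for non-reversible Finsler metrics and more general Hamiltonians, and to Rademacher~\cite{Ra26} for generic potentials. They give no rate. On hyperbolic manifolds Luo and Markovi\'c~\cite{LM} found embedded collars of polynomial width around \emph{most} closed geodesics. The related problem of gaps in the length spectrum in negative curvature is studied in \cite{Sch} and \cite{DK}.

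The closest quantitative work is that of Canzani and Galkowski~\cite{CG}. For a \emph{predominant} set of $C^r$ Riemannian metrics, $r\ge3$, they prove a non-degeneracy estimate for almost closed orbits in the cosphere bundle and deduce $N(T)\le\exp(CT^{\Omega})$. Their exponent $\Omega>1$ grows with $n$ and $r$, and they conjecture that every $\Omega>1$ is admissible. For the counting function, Theorem~\ref{thm:three} gives $\Omega=1$, with prevalence in place of predominance. This is an analogue for geodesic flows of the theorem of Artin and Mazur~\cite{AM}.

Estimating probabilities by discretizing initial conditions, and treating orbits close to a multiple cover separately, are ideas of Yomdin~\cite{Yo} and Kaloshin and Hunt~\cite{KH}, which are also used in~\cite{CG}. These authors induct on the period, and the repeated losses in this induction produce a superlinear exponent. We replace the induction by Lemma~\ref{lem:periods}, which rests on the observation that a closed geodesic can be close to multiple covers on at most $2n-1$ well separated scales, however long it is. One can view this as a quantitative relative of the \emph{virtual periods} of Chow, Mallet-Paret and Yorke~\cite{CMY}. Eigenvalues are controlled in Lemma~\ref{lem:box} by the classical monotonicity along positive paths of symplectic matrices.

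To see that the rate is optimal, choose one point on each closed geodesic. Comparing volumes gives $N(T)\le C\Delta(T)^{-n}$, so $\Delta$ decays exponentially whenever $N$ grows exponentially. Contreras~\cite{Co} proved that on a compact simply-connected manifold the geodesic flow has a non-trivial hyperbolic basic set for a $C^2$-open and dense set of Riemannian metrics. Such a basic set persists under $C^2$-small perturbations, and it forces $N(T)\ge e^{aT}$ for some $a>0$ and all large $T$. Together with Theorems~\ref{thm:one} and~\ref{thm:three} this yields:

\begin{theorem}\label{thm:four}
Let $M$ be simply-connected, $n\ge3$ and $3\le r<\infty$. The Riemannian metrics of class $C^r$ which satisfy
$$
e^{-CT}\le\Delta(T)\le e^{-T/C},\qquad e^{T/C}\le N(T)\le e^{CT}
$$
for some $C>0$ and all large $T$ are dense in the $C^2$-topology. The upper bound for $\Delta$ holds on a $C^2$-open and dense set.
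\end{theorem}

We do not know whether the factor $h$ in Theorem~\ref{thm:two} can be replaced by a constant, cf.\ Remark~\ref{rem:smooth}.

\section{Perturbing the metric in a single box}\label{sec:box}
We treat two cases simultaneously. In case (R) the metric $f$ is reversible and $u$ is a function on $M$. In case (N) the metric is arbitrary and $u$ is a function on $X$. Put $m=n-1$ and let $\bar v$ be the direction opposite to $v$. We embed $X$ smoothly in a Euclidean space in such a way that $|v-\bar v|\ge4$ for all $v$.

Fix finitely many smooth charts of $M$ and compact subsets of their domains which cover $M$. A \emph{size} is a sufficiently small number of the form $\rho=2^{-j}$. For every size choose a $\rho^2$-dense subset of $X$ with at most $\rho^{-4n}$ elements. For each element $v$ of this set take a chart whose compact subset contains $\pi v$. Composing it with a Euclidean motion and with multiplication by $1/\rho$, we get coordinates $(\tau,x)\in\R\times\R^m$ in which $\pi v=(0,0)$ and $v$ is the direction of $\partial_\tau$. The \emph{box} $B\subset X$ of size $\rho$ with \emph{centre} $v$ consists of the directions $w$ over $\{|\tau|\le1,\ |x|\le1\}$. In case (N) we also require $|w-v|\le1$.

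Let $\chi\ge0$ be a smooth even function with compact support in $(-1,1)$ and with $\chi=1$ on $[-\frac12,\frac12]$. Put $\psi=\chi(\tau)\chi(|x|)$ in case (R) and $\psi=\chi(\tau)\chi(|x|)\chi(|w-v|)$ in case (N). The box carries the functions
$$
\phi_0=\psi\,|x|^2,\qquad \phi_i=\psi\,x_i,\qquad \phi_{m+i}=\psi\,\tau x_i\qquad(1\le i\le m),
$$
whose $C^k$-norms on $X$ are $O(\rho^{-k})$. We define $\mu$ as the distribution of
\begin{equation}\label{eq:u}
u=\sum_{\rho}\ \sum_{B\text{ of size }\rho}\ \sum_{i=0}^{2m}\rho^{s}\,\zeta_{B,i}\,\phi_{B,i},
\end{equation}
where the coefficients $\zeta_{B,i}$ are independent and uniformly distributed in $[-1,1]$. For finite $r$ we take $s=4n+r+1$. For $r=\infty$ we take a function $s=s(\rho)\ge4n+4$ tending to infinity as $\rho\to0$, which is specified in Section~\ref{sec:proof}. The series converges in $C^r$, uniformly in the coefficients. Therefore $\mu$ has compact support, and the metrics $e^{\epsilon u}f$, for all values of the coefficients, form a $C^3$-compact family $\F$ of Finsler metrics. In case (N) this requires $\epsilon$ to be small.

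From now on the constants $C,K,\iota$ and those implied by $O(\cdot)$ are uniform over $\F$ and over all boxes, and $C$ may change from line to line. Sizes are as small, and lengths $T$ as large, as these constants require.

For a geodesic $c$ let $\gamma(t)\in X$ be the direction of $c'(t)$. The geodesic flow $\varphi^t$ on $X$ is conjugate to the Hamiltonian flow of the dual metric. The dual metric is $C^3$, and the conjugacy is the Legendre transformation, which is $C^2$. By Gronwall's inequality there is therefore $K\ge1$ such that for $T\ge1$:
\begin{equation}\label{eq:flow}
\begin{gathered}
\text{for $|t|\le2T$ the Lipschitz constant of $\varphi^t$ and the first and}\\
\text{second derivatives of $(t,v)\mapsto\varphi^t(v)$ are at most $e^{KT}$.}
\end{gathered}
\end{equation}
We fix $\iota>0$ so small that closed geodesics are longer than $2\iota$ and that
\begin{equation}\label{eq:iota}
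d(c(t),c(t'))\ge |t-t'|/C\qquad\text{for }|t-t'|\le\iota .
\end{equation}
We also require that $\tau$ increases strictly, for the time $2\iota$ before and after, along any geodesic whose direction comes close to the centre of a box.

Now fix a box $B$ and all coefficients except those of $B$. The metric is then $f_\xi=e^{\phi}f_0$, where $f_0\in\F$, $\phi=\sum\xi_i\phi_i$, and
$$\xi=(\xi_0,\xi')=\epsilon\rho^s\zeta_B\in[-\epsilon\rho^s,\epsilon\rho^s]^{2m+1}.$$
Geodesics crossing $B$ close to the $\tau$-axis are graphs $x(\tau)$. They are the extremals of the Lagrangian $e^\phi\La$, where
$$
\La(\tau,x,\dot x)=\rho^{-1}f_0(\partial_\tau+\dot x\cdot\partial_x)
$$
is strictly convex in $\dot x$. Put $p=\partial_{\dot x}\La$ and $p^0=\partial_{\dot x}\La(0,0,0)$. On the directions over $\tau=\pm1$ near the axis we use the coordinates $z=(x,p-p^0)\in\R^{2m}$, $|z|<1/C$. They do not depend on $\xi$. The subsets $|z|<\sqrt\rho$ are the \emph{entrance} $\Sigma^-$ and the \emph{exit} $\Sigma^+$ of $B$. A geodesic with a direction $2\rho^2$-close to the centre crosses $B$ from $\Sigma^-$ to $\Sigma^+$, because along it $z=O(\rho)$. Let $S=S_\xi$ be the transition map from $\tau=-1$ to $\tau=1$, and let $S'$ be its derivative with respect to $z$.

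\begin{lemma}\label{lem:box}
The maps $S_\xi$ are symplectic, and their first and second derivatives are bounded by $C$. Let $z\in\Sigma^-$, $w\in\R^{2m}$ and $0<\delta\le1$.

(a) For fixed $\xi_0$, the set of all $\xi'$ with $|S_\xi(z)-w|\le\delta$ has diameter $\le C\delta$.

(b) Let $A$ be a real symplectic matrix and $\lambda\in\mathbb C$, $|\lambda|=1$. The set of all $\xi$ such that
$$
|S_\xi(z)-w|\le\delta\qquad\text{and}\qquad |S'_\xi(z)Y-\lambda AY|\le\delta\ \text{ for some unit vector }Y\in\mathbb C^{2m}
$$
has Lebesgue measure $\le C\delta^{2m+1}$. The constant does not depend on $A$.
\end{lemma}

\begin{proof}
If $H$ is the Legendre transform of $\La$, then $S_\xi$ is a transition map of the Hamiltonian $H_\xi=e^\phi H(\tau,x,e^{-\phi}p)$, which is $C^3$ in $(\xi,\tau,x,p)$. Hence $S_\xi(z)$ is symplectic in $z$ and $C^2$ in $(\xi,z)$, and in the $C^2$-topology it depends continuously on $\La\in C^3$.

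Let $\La^0(\dot x)=\La(0,0,\dot x)$, and let $S^0_\xi$ be the map obtained by using $\La^0$ in place of $\La$. The functions $\La^0$ lie in a $C^3$-compact set of strictly convex functions. By the rescaling and the compactness of $\F$, we have $\La-\La^0\to0$ in $C^3$ as $\rho\to0$, uniformly. Thus the derivatives of $S_\xi(z)$ of order $\le2$ are bounded. For $z\in\Sigma^-$ they agree with those of $S^0_\xi(z)$ at $(\xi,z)=(0,0)$ up to errors $o(1)$ as $\rho\to0$.

For $\xi=0$ the extremals of $\La^0$ are the lines $x=a+\tau b$, and $(a,b)$ are coordinates for the initial point $z$. Along such a line $\partial_{\xi_i}H_\xi=-\phi_i\La^0(b)$. Let $J$ be the standard symplectic matrix. Variation of constants gives
$$
\partial_{\xi_i}S^0_\xi(z)\big|_{\xi=0}=-(S_0^0)'(z)\,J\,\nabla\Psi_i(z),\qquad
\Psi_i=\La^0(b)\int_{-1}^1\phi_i(\tau,a+\tau b)\,d\tau .
$$
Put $k_j=\int\tau^j\chi(\tau)\,d\tau$. Since $\chi$ is even, we have near $z=0$
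$$
\Psi_0=\La^0(b)\,(k_0|a|^2+k_2|b|^2),\qquad \Psi_i=\La^0(b)\,k_0a_i,\qquad\Psi_{m+i}=\La^0(b)\,k_2b_i .
$$
So at $z=0$ the gradients of $\Psi_1,\dots,\Psi_{2m}$ form a basis, and $\Psi_0$ has a critical point with positive definite Hessian $Q$. With $P_0=(S^0_0)'(0)$ and an invertible matrix $E$ we obtain
\begin{equation}\label{eq:derivatives}
\begin{aligned}
\partial_{\xi'}S&=E+o(1),&\qquad \partial_{\xi_0}S&=o(1),\\
S'&=P_0+o(1),&\qquad \partial_{\xi_0}S'&=-P_0JQ+o(1).
\end{aligned}
\end{equation}
By compactness $|E^{-1}|,|Q^{-1}|\le C$. If $\xi$ and $\tilde\xi$ both satisfy $|S_\xi(z)-w|\le\delta$, the first line of \eqref{eq:derivatives} gives
\begin{equation}\label{eq:xi}
|\xi'-\tilde\xi'|\le C\delta+o(1)\,|\xi_0-\tilde\xi_0| .
\end{equation}
This proves (a).

Let $\xi,\tilde\xi$ belong to the set in (b), with unit vectors $Y,\tilde Y$. Write $P=S'_\xi(z)$ and $\tilde P=S'_{\tilde\xi}(z)$. Let $\omega(U,V)=\langle JU,V\rangle$ be the Hermitian extension of the symplectic form, which is preserved by real symplectic matrices. The vectors $AY$ and $A\tilde Y$ are bounded because $PY$ and $\tilde P\tilde Y$ are. As $|\lambda|=1$, it follows that
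$$
\omega(PY,\tilde P\tilde Y)=\omega(AY,A\tilde Y)+O(\delta)=\omega(\tilde PY,\tilde P\tilde Y)+O(\delta).
$$
On the other hand, \eqref{eq:derivatives} and \eqref{eq:xi} give $P-\tilde P=(\xi_0-\tilde\xi_0)(-P_0JQ+o(1))+O(\delta)$. Inserting this, we find
$$
(\xi_0-\tilde\xi_0)\big(\langle QY,\tilde Y\rangle+o(1)\big)=O(\delta).
$$
Choose $\nu>0$ so small that there are no $2m+1$ unit vectors in $\mathbb C^{2m}$ with $|\langle QY,\tilde Y\rangle|\le\nu$ for each pair. This is possible, since for small $\nu$ their Gram matrix with respect to $Q$ would be invertible. Then among any $2m+1$ points of our set there are two with $|\xi_0-\tilde\xi_0|\le C\delta$. Hence the values of $\xi_0$ are covered by $2m$ intervals of length $O(\delta)$. Now (b) follows from (a) and Fubini's theorem.
\end{proof}

\section{Almost periods of closed geodesics}\label{sec:periods}
The two lemmas of this section hold for every metric in $\F$. Let $T$ be large and put
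$$\vartheta=e^{-4KT}.$$
The first lemma selects one scale out of a bounded number. On this scale a closed geodesic looks like a $k$-fold cover of a loop without close returns, and the approximation is much finer than the scale itself.

\begin{lemma}\label{lem:periods}
Let $c$ be a prime closed geodesic of length $L\le T$. Let $\theta_0,\dots,\theta_{4n}$ be positive numbers with $\theta_0=\vartheta$ and $\theta_{j+1}\le\theta_j^2$. Then there are integers $0\le j\le 4n-2$ and $1\le k\le CT$ such that, with $\ell=L/k$:

(a) $|\gamma(t+i\ell)-\gamma(t)|\le\theta_{j+1}$ for all $t\in\R$ and $i\in\Z$.

(b) If $|\gamma(t)-\gamma(t')|\le\theta_j^2$, then $t-t'$ lies within $\theta_j$ of $\ell\Z$.
\end{lemma}

\begin{proof}
For $\sigma\in\R/L\Z$ put $D(\sigma)=\max_t|\gamma(t+\sigma)-\gamma(t)|$. This function is even and subadditive, and it is positive for $\sigma\ne0$ because $c$ is prime. We have $D(\sigma)\le C|\sigma|$, and by \eqref{eq:iota} also $D(\sigma)\ge|\sigma|/C$ for $|\sigma|\le\iota$. Periodicity and \eqref{eq:flow} give
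\begin{equation}\label{eq:D}
D(\sigma)\le e^{KT}|\gamma(t+\sigma)-\gamma(t)|\qquad\text{for every }t.
\end{equation}
Let $\mathcal Q\subset\R/L\Z$ be the set of elements of order $\le\lceil T/\iota\rceil$. For any $\sigma$ the pigeonhole principle gives $1\le q\le\lceil T/\iota\rceil$ with $|q\sigma|\le\iota$. Then $|q\sigma|\le CD(q\sigma)\le CqD(\sigma)$. Hence
\begin{equation}\label{eq:torsion}
\text{for every $\sigma$ there is $\sigma^*\in\mathcal Q$ with}\quad|\sigma-\sigma^*|+D(\sigma^*)\le CD(\sigma).
\end{equation}

We claim that there are no non-zero $\sigma_1,\dots,\sigma_{2n}\in\mathcal Q$ with $D(\sigma_1)\le\vartheta$ and $D(\sigma_{i+1})\le\vartheta D(\sigma_i)$. Suppose there were. Consider the vector valued functions
$$y_i(t)=\gamma(t+\sigma_i)-\gamma(t)$$
in the Hilbert space $L^2(\R/L\Z,dt/L)$. By \eqref{eq:D} we have $\|y_i\|\ge e^{-KT}D(\sigma_i)$. Let $W$ be the space of functions $[0,L)\ni t\mapsto d\varphi^t(b)$ with $b\in T_{\gamma(0)}X$. It has dimension $2n-1$. By Taylor's formula and \eqref{eq:flow}, the distance from $y_i$ to $W$ is $O(e^{KT}D(\sigma_i)^2)$. So the unit vectors $y_i/\|y_i\|$ lie within $O(e^{2KT}\vartheta)$ of $W$.

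These unit vectors are also almost orthogonal. Let $i<i'$, let $q\le CT$ be the order of $\sigma_{i'}$, and let $\Pi$ be the average over the shifts by multiples of $\sigma_{i'}$. This is an orthogonal projection commuting with all shifts, and $\Pi y_{i'}=0$. We have $\|\gamma-\Pi\gamma\|\le qD(\sigma_{i'})$, hence $\|y_i-\Pi y_i\|\le2qD(\sigma_{i'})$. It follows that
$$
\frac{|\langle y_i,y_{i'}\rangle|}{\|y_i\|\,\|y_{i'}\|}\le\frac{2qD(\sigma_{i'})}{e^{-KT}D(\sigma_i)}\le CTe^{KT}\vartheta .
$$
For large $T$ the projections of the $2n$ vectors $y_i$ to $W$ would thus be linearly independent. This contradiction proves the claim.

By the claim, one of the $2n$ intervals $(\theta_{j+1},\theta_j]$, $j=0,2,\dots,4n-2$, contains no value of $D$ on $\mathcal Q$. For this $j$ put
$$
\Lambda=\{\sigma\in\mathcal Q\,;\,D(\sigma)\le\theta_j\}=\{\sigma\in\mathcal Q\,;\,D(\sigma)\le\theta_{j+1}\}.
$$
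Let $\sigma,\sigma'\in\Lambda$. By \eqref{eq:torsion} there is $\sigma^*\in\Lambda$ with $|\sigma+\sigma'-\sigma^*|\le C\theta_{j+1}$. The element $\sigma+\sigma'-\sigma^*$ has order $\le(CT)^3$, and $C\theta_{j+1}<L/(CT)^3$, so it is zero. Therefore $\Lambda$ is a finite subgroup of the circle. It is cyclic of some order $k\le CT$, and is generated by $\ell=L/k$. This gives (a). Under the assumption of (b), \eqref{eq:D} gives $D(t-t')\le e^{KT}\theta_j^2$. Since $Ce^{KT}\theta_j^2\le\theta_j$, it follows from \eqref{eq:torsion} that $t-t'$ is within $\theta_j$ of an element of $\Lambda$.
\end{proof}

The second lemma finds places on a geodesic where no other strand crosses it at a noticeable angle.

\begin{lemma}\label{lem:free}
Let $c,\tilde c$ be closed geodesics of length $\le T$, possibly equal, and let $\Gamma\subset X$ be the set of their directions.

(a) Let $0<\theta\le\vartheta$. Every interval of length $\iota/3$ contains a time $t_0$ such that each $w\in\Gamma$ with $d(\pi w,c(t_0))\le\theta^4$ satisfies
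$$|w-\gamma(t_0)|\le\theta\qquad\text{or}\qquad|\bar w-\gamma(t_0)|\le\theta .$$

(b) In case (R) we have $|\overline{\gamma(t')}-\gamma(t)|>\vartheta$ for all $t,t'$.
\end{lemma}

\begin{proof}
(a) Cut the two geodesics into $q\le CT$ arcs of length $\le\iota$. Choose $q+1$ times in the interval, with spacing $\theta^2$. Suppose the assertion fails for each of them. Then for two of these times $t\ne t'$ it fails because of directions $w,w'$ of the same arc.

We work in one of the fixed charts. The chord from $c(t)$ to $c(t')$ has length between $\theta^2/C$ and $Cq\theta^2$. The chord from $\pi w$ to $\pi w'$ differs from it by $O(\theta^4)$, so the two chords make an angle $O(\theta^2)$. By \eqref{eq:iota} both chords span geodesic arcs of length $O(q\theta^2)$. Since geodesics have bounded curvature in the chart, the lines spanned by $\gamma(t)$ and $w$ make angles $O(q\theta^2)$ with the respective chords. Hence $w$ or $\bar w$ is within $O(q\theta^2)$ of $\gamma(t)$. For large $T$ this is less than $\theta$, contrary to the choice of $w$.

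(b) We may assume $0\le t'-t\le T$. Put $a=(t'-t)/2$. By reversibility $\varphi^a$ maps $\gamma(t)$ and $\overline{\gamma(t')}$ to the opposite directions $\gamma(t+a)$ and $\overline{\gamma(t+a)}$. These have distance $\ge4$, and \eqref{eq:flow} gives the result.
\end{proof}

We apply (a) as follows. Let $\rho\le\theta^5$ be a size, and let $B$ be a box of this size whose centre is $\rho^2$-close to $\gamma(t_0)$. We call $B$ a \emph{box at} $\gamma(t_0)$. The alternative in (a) then holds for all $w\in\Gamma\cap B$. In case (N) its second possibility is excluded for these $w$, since $w$ is within distance $1$ of the centre and $|w-\bar w|\ge4$.

\section{Perturbing long geodesic arcs}\label{sec:arcs}
With a size $\rho$ we associate the numbers
$$
T_\rho=\frac{\log(1/\rho)}{10K},\qquad\eta=\eta(\rho)=\rho^{7ns}.
$$
Consider a geodesic arc of length $<T_\rho$ ending on the entrance of a box of size $\rho$. The flow is uniformly transverse to the hypersurface $\tau=-1$. By \eqref{eq:flow} and the implicit function theorem, every geodesic whose initial direction is $\rho^2$-close to that of the arc meets this hypersurface at a time $\iota$-close to the length of the arc. By the choice of $\iota$ this time is unique. The coordinates $z$ of the meeting point are a $C^2$ function of the initial direction. Its first and second derivatives are $O(\rho^{-1}e^{3KT_\rho})$, where the factor $\rho^{-1}$ comes from the rescaling. In particular they are at most $\rho^{-2}$. The same holds backwards in time for exits.

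For an arc from a point $w$ of an exit to a point $z$ of an entrance we obtain a transition map $G$, defined on the $\rho^3$-ball around $w$, with
\begin{equation}\label{eq:G}
G(w)=z,\qquad|G'|\le\rho^{-2},\qquad|G''|\le\rho^{-2}.
\end{equation}
It is symplectic, because the canonical symplectic form restricts to $\rho\,dp\wedge dx$ on all entrances and exits.

Given one or two boxes of size $\rho$, an \emph{outer arc} is a geodesic arc of length $<T_\rho$ which starts on one of their exits, ends on one of their entrances, and whose directions avoid the supports of their functions $\phi_i$. The outer arcs and the germs of their transition maps do not depend on the coefficients of these boxes. We call the size $\rho$ \emph{bad} for a metric in $\F$ if one of the following occurs.

\smallskip
(I) There are a box of size $\rho$, an outer arc from $w\in\Sigma^+$ to $z\in\Sigma^-$, a root of unity $\lambda$ of order $\le T_\rho^2$ and a unit vector $Y\in\mathbb C^{2m}$ with
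$$
|S(z)-w|<\eta,\qquad|G'(w)S'(z)Y-\lambda Y|<\eta .
$$

(II) We have $n\ge3$, and there are two disjoint boxes $B_1,B_2$ of size $\rho$ and two outer arcs $\alpha,\beta$ with $d(\alpha,\beta)<\eta$. In some order, their initial points are $w_1\in\Sigma_1^+$, $w_2\in\Sigma_2^+$ and their end points are $z_1\in\Sigma^-_1$, $z_2\in\Sigma_2^-$. Moreover $|S_i(z_i)-w_i|<\eta$ for $i=1,2$.

\smallskip
Both conditions are open in the coefficients.

\begin{lemma}\label{lem:bad}
Almost surely only finitely many sizes are bad.
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma it suffices to bound the probabilities of (I) and (II) by $\rho$. We use $s\ge4n+4\ge12$.

(I) Fix the box, the root $\lambda$, and all coefficients except the parameter $\xi$ of the box. Sort the outer arcs into $O(T_\rho\eta^{-2m})$ classes, so that within a class the initial points differ by at most $\eta$ and the lengths by at most $\iota/2$. In each class choose an arc, with data $w_*,z_*,G_*$, and put $A=G_*'(w_*)^{-1}$. This matrix is symplectic, hence $|A|=|G'_*(w_*)|\le\rho^{-2}$. By \eqref{eq:G}, every arc of the class satisfies
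$$|z-z_*|\le\rho^{-2}\eta,\qquad |G'(w)-G_*'(w_*)|\le\rho^{-2}\eta .$$
If (I) holds for $\xi$ with such an arc, then
$$
|S_\xi(z_*)-w_*|\le C\rho^{-2}\eta,\qquad|S_\xi'(z_*)Y-\lambda AY|\le C\rho^{-6}\eta .
$$
Apply Lemma~\ref{lem:box}(b) with $\delta=\rho^{-7}\eta$. The parameter $\xi$ is uniformly distributed in a cube of side $2\epsilon\rho^s$. There are at most $\rho^{-4n}$ boxes and $T_\rho^4$ roots. So the probability of (I) is at most
$$
C\rho^{-4n}\,T_\rho^5\,\eta^{-2m}\big(\rho^{-7-s}\eta\big)^{2m+1}\le\eta\,\rho^{-4ns}\le\rho .
$$

(II) Fix the two boxes and the way in which the arcs connect them. Fix also all coefficients except the two parameters $\xi'\in\R^{2m}$ of the boxes. As the boxes are disjoint, $S_i$ depends only on the parameter of $B_i$. Sort the arcs $\beta$ into $O(T_\rho\eta^{-2m})$ classes as before, and fix a class with a representative $\beta_*$. Every arc of this class stays within $\eta/\rho$ of $\beta_*$. Hence $\alpha$ has a direction $v$ with $d(\pi v,\beta_*)\le2\eta/\rho$.

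The directions over the curve $\beta_*$ form a set of dimension $1+(n-1)=n$. Accordingly, the set of all such $v$ is covered by $O(T_\rho\eta^{-n})$ sets of diameter $O(\eta/\rho)$. Sort the arcs $\alpha$ by the set containing $v$, and by the lengths of their two parts before and after $v$, up to $\iota/2$. This gives $O(T_\rho^3\eta^{-n})$ classes.

The classes of $\alpha$ and $\beta$ determine $w_1,w_2,z_1,z_2$ up to $O(\rho^{-3}\eta)$. By Lemma~\ref{lem:box}(a), the conditions $|S_i(z_i)-w_i|<\eta$ then confine each of the two parameters $\xi'$ to a set of diameter $\rho^{-4}\eta$. Since $4m-2m-n=n-2\ge1$, the probability of (II) is at most
$$
C\rho^{-8n}\,T_\rho^4\,\eta^{-2m-n}\big(\rho^{-4-s}\eta\big)^{4m}\le\eta^{n-2}\rho^{-6ns}\le\rho .\qedhere
$$
\end{proof}

\section{Proof of Theorems~\ref{thm:one}, \ref{thm:two} and \ref{thm:three}}\label{sec:proof}
\begin{proof}
By Lemma~\ref{lem:bad} it is enough to consider a metric in $\F$ with only finitely many bad sizes. Let $T$ be so large that no size $\le\vartheta=e^{-4KT}$ is bad. Put $\theta_0=\vartheta$. For $j=0,\dots,4n$ let $\rho_j$ be the largest size $\le\theta_j^{10}$, and put
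$$
\theta_{j+1}=\rho_j^4\,\eta(\rho_j).
$$
Then $\theta_{j+1}\le\theta_j^2$ and $T_{\rho_j}\ge4T$. We abbreviate $\theta_*=\theta_{4n}$. All closed geodesics below are prime and have length $\le T$.

\smallskip
\emph{Step 1: In Lemma~\ref{lem:periods} we always have $k=1$.}
Let $j,k,\ell$ be given by that lemma for a closed geodesic $c$ of length $L$. Write $\rho=\rho_j$ and $\eta=\eta(\rho)$. Apply Lemma~\ref{lem:free}(a) with $\tilde c=c$ and $\theta=\theta_j^2$ to get a time $t_0\in[0,L]$, and let $B$ be a box of size $\rho$ at $\gamma(t_0)$. Every $\gamma(t)\in B$ is within $\theta_j^2$ of $\gamma(t_0)$. In case (R) this uses Lemma~\ref{lem:free}(b). By Lemma~\ref{lem:periods}(b), $t$ is then within $\theta_j$ of $t_0+\ell\Z$.

Together with Lemma~\ref{lem:periods}(a) this shows that $\gamma$ meets $B$ in exactly $k$ crossings, from $z_i\in\Sigma^-$ to $w_i=S(z_i)\in\Sigma^+$, $i\in\Z/k\Z$, and that
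$$
|z_i-z_0|\le C\theta_{j+1}/\rho=C\rho^3\eta .
$$
The arcs between the crossings are outer arcs of length $\ell+O(\rho)$. Let $G$ be the transition map of the arc from $w_0$ to $z_1$, and put
$$R=G\circ S,\qquad P=G'(w_0)S'(z_1).$$
Then $R(z_i)=z_{i+1}$ for all $i$. By \eqref{eq:G} and Lemma~\ref{lem:box},
\begin{equation}\label{eq:linear}
|R'(z)-P|\le C\rho\,\eta\le\eta/2\qquad\text{for }|z-z_0|\le C\rho^3\eta .
\end{equation}
Moreover $|S(z_1)-w_0|<\eta$. Since (I) does not occur, we have
\begin{equation}\label{eq:nondeg}
|PY-\lambda Y|\ge\eta|Y|\quad\text{for all $Y\in\mathbb C^{2m}$ and all roots of unity $\lambda$ of order}\le T^2.
\end{equation}
By \eqref{eq:linear} the differences $y_i=z_{i+1}-z_i$ satisfy $|y_{i+1}-Py_i|\le\eta|y_i|/2$. For $\lambda^k=1$ put $\hat y(\lambda)=\sum_i\lambda^{-i}y_i$. We have $k\le CT\le T^2$, so \eqref{eq:nondeg} and Parseval's identity give
$$
\eta^2\sum_\lambda|\hat y(\lambda)|^2\le\sum_\lambda|(\lambda-P)\hat y(\lambda)|^2\le\frac{\eta^2}4\sum_\lambda|\hat y(\lambda)|^2 .
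$$
Hence all $z_i$ coincide. Since $c$ is prime, $k=1$.

In particular $P$ is the linearized Poincar\'e map of $c$. By \eqref{eq:nondeg} its eigenvalues have distance $\ge\theta_*$ from all roots of unity of order $\le T^2$.

\smallskip
\emph{Step 2: If $|\gamma(t)-\tilde\gamma(\tilde t\,)|\le\theta_*^2$ for closed geodesics $c,\tilde c$, then $\gamma$ and $\tilde\gamma$ are the same orbit. If $c=\tilde c$, then moreover $|t-\tilde t\,|\le\vartheta$.}
The second statement follows from Step 1 and Lemma~\ref{lem:periods}(b). For the first we may assume that $t=\tilde t=0$ and that the lengths satisfy $L\le\tilde L$. By \eqref{eq:flow} the two orbits stay within $\theta_*$ of each other for times $|t|\le2T$. Thus $|\tilde\gamma(L)-\tilde\gamma(0)|\le2\theta_*$. By Lemma~\ref{lem:periods}(b) for $\tilde c$, where again $k=1$, the number $L$ is within $\vartheta$ of a multiple of $\tilde L$. As $2\iota<L\le\tilde L$, this means $\tilde L-L\le\vartheta$.

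Take $j,\rho,\eta,B,R,P,z_0$ for $c$ as in Step 1. The orbit $\tilde\gamma$ crosses the entrance of $B$ at a point $\tilde z$ with $|\tilde z-z_0|\le C\theta_*/\rho\le C\rho^3\eta$. It closes up after the time $\tilde L\le L+\vartheta$, so $R(\tilde z)=\tilde z$. By \eqref{eq:linear} the vector $y=\tilde z-z_0$ satisfies $|Py-y|\le\eta|y|/2$. Now \eqref{eq:nondeg} with $\lambda=1$ gives $y=0$, as claimed.

Choosing one direction on each orbit, we obtain a $\theta_*^2$-separated subset of $X$. Hence
\begin{equation}\label{eq:count}
N(T)\le C\theta_*^{-2(2n-1)} .
\end{equation}

\smallskip
\emph{Step 3: If $n\ge3$, then $\Delta(T)\ge\theta_{4n+1}$.}
Write $\theta=\theta_*^2$, $\rho=\rho_{4n}$ and $\eta=\eta(\rho)$. Suppose that $d(c(t),\tilde c(\tilde t\,))<\eta$, where either $c,\tilde c$ are geometrically distinct, or $c=\tilde c$ and $|t-\tilde t\,|\ge\iota$. Let $\Gamma$ be the set of directions of $c$ and $\tilde c$. Lemma~\ref{lem:free}(a) provides times
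$$t_1\in[t+\iota/3,\ t+2\iota/3]\ \text{ on }c,\qquad t_2\in[\tilde t+\iota/3,\ \tilde t+2\iota/3]\ \text{ on }\tilde c .$$
Let $B_1$ and $B_2$ be boxes of size $\rho$ at $\gamma(t_1)$ and $\tilde\gamma(t_2)$.

Let $w\in\Gamma$ with $d(\pi w,c(t_1))\le\theta^4$. If $|w-\gamma(t_1)|\le\theta$, then by Step 2 we have $w=\gamma(t')$ with $|t'-t_1|\le\vartheta$. Otherwise $|\bar w-\gamma(t_1)|\le\theta$. In case (R) this is impossible. Indeed, $\bar w$ lies on the reverse of $\gamma$ or of $\tilde\gamma$, and by Step 2 this reverse would be the orbit $\gamma$. That contradicts Lemma~\ref{lem:free}(b) or the assumption that $c,\tilde c$ are geometrically distinct. In case (N) such a direction $w$ does not lie in $B_1$. Therefore $\Gamma$ meets $B_1$ in a single crossing. The same holds for $B_2$.

The two boxes are disjoint. If they were not, the preceding argument would apply to $w=\tilde\gamma(t_2)$. The first possibility is excluded, because for $c=\tilde c$ we have $|t_1-t_2|\ge2\iota/3$. The second can only occur in case (N), and there it puts the two centres at a distance greater than $2$, so the boxes cannot meet.

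Removing the two crossings from $\Gamma$ leaves two outer arcs. One contains $c(t)$ and the other $\tilde c(\tilde t\,)$. For $c=\tilde c$ this holds because the cyclic order of the times is $t,t_1,\tilde t,t_2$. Thus (II) occurs, a contradiction. The remaining pairs of points, with $c=\tilde c$ and $|t-\tilde t\,|\le\iota$, are covered by \eqref{eq:iota}. We conclude that $\Delta(T)\ge\min(1/C,\eta/T)\ge\theta_{4n+1}$.

\smallskip
\emph{Step 4: The size of the scales.}
Since $\rho_j\ge\theta_j^{11}$, we have
\begin{equation}\label{eq:recursion}
\theta_{j+1}\ge\theta_j^{\,80ns(\rho_j)} .
\end{equation}
For finite $r$ the number $s$ is constant, so
$$
\theta_*\ge\theta_{4n+1}\ge\exp\big(-4K(80ns)^{4n+1}\,T\big).
$$
Steps 1--3 now prove Theorems~\ref{thm:one} and~\ref{thm:three} for all $T$ beyond some $T_0$. For $T<T_0$ we use the estimates at $T_0$ and enlarge $C$. This is possible since there are no closed geodesics of length $\le2\iota$.

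For $r=\infty$ we may assume that $h$ is non-decreasing and that $1\le h(T)\le T$ for $T\ge1$. Define
$$
s(\rho)=\max\Big\{4n+4,\ \frac1{80n}\,h\big(|\log\rho|^{1/3}\big)^{1/(8n+2)}\Big\}.
$$
For large $T$ and all $\rho\ge e^{-T^3}$ we have $80ns(\rho)\le h(T)^{1/(8n+2)}$. Induction with \eqref{eq:recursion} gives
$$\theta_j\ge\vartheta^{\,h(T)^{j/(8n+2)}}\qquad\text{for }j\le4n+1 .$$
At each step this bound ensures $\rho_j\ge\theta_j^{11}\ge e^{-44KT^{3/2}}\ge e^{-T^3}$, so the induction can be continued. Hence $\theta_{4n+1}\ge\exp(-4KT\sqrt{h(T)}\,)$. Since $\sqrt{h(T)}=o(h(T))$, Steps 1--3 give Theorem~\ref{thm:two} and the last assertion of Theorem~\ref{thm:three}.
\end{proof}

\begin{remark}[Smooth metrics]\label{rem:smooth}
The boxes used for geodesics of length $T$ are exponentially small in $T$. In a $C^\infty$ perturbation the amplitude of a function supported in such a box must be smaller than every power of its size. This is the only source of the factor $h$ in Theorem~\ref{thm:two}. It remains open whether $\Delta(T)\ge e^{-CT}$ holds for a prevalent, or even a $C^\infty$-dense, set of smooth metrics.
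\end{remark}

\begin{remark}[Surfaces]
The assumption $n\ge3$ enters only through the factor $\eta^{n-2}$ in the estimate for (II). On a surface a transverse crossing of non-degenerate closed geodesics survives small perturbations, so Theorem~\ref{thm:one} cannot hold there. Step 2 is still valid. Thus for almost every $C^r$ metric on a surface the closed orbits of period $\le T$ are exponentially separated in the space of directions.
\end{remark}

\end{document}
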